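\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ar}{\rightarrow}
\newcommand{\opn}{\operatorname}
\newcommand{\mcal}[1]{\mathcal{#1}}
\newcommand{\mrm}[1]{\mathrm{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\Ht}{\widetilde{\mathrm{H}}}
\newcommand{\Li}{\mathrm{L} i^{*}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\newcommand{\rmitem}[1]{\item[\textup{(#1)}]}

\title[Derived Equivalences and Orientation]
{Derived Equivalences, Semistable Sheaves and the Orientation of a
Hyperk\"ahler Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

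\begin{abstract}
Let $X$ and $Y$ be complex projective hyperk\"ahler varieties. By a
theorem of Taelman \cite{Ta}, an equivalence $\Db(Y) \ar \Db(X)$
induces a Hodge isometry between their real Mukai spaces. These spaces
have four positive directions, which are naturally oriented.

We prove that the isometry always preserves this orientation. For K3
surfaces this was conjectured by Szendr\H{o}i \cite{Sz} and proved by
Huybrechts, Macr\`{\i} and Stellari \cite{HMS2}. Our result holds in
every dimension and for every deformation type.

The proof applies Langton's elementary modifications to the
Fourier--Mukai kernel, along a very general twisted formal deformation
of $Y$. The kernel is thereby replaced by a sheaf, and the orientation
is read off from the Bogomolov inequality or from the support of that
sheaf.

As an application we determine the image of the derived monodromy
group on the Mukai space for varieties of $\mrm{K3}^{[n]}$ type, when
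$n = 2$ or $n - 1$ is a prime power.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $X$ and $Y$ be complex projective K3 surfaces. By the work of
Mukai and Orlov, an equivalence $\Db(Y) \ar \Db(X)$ of bounded derived
categories of coherent sheaves induces a Hodge isometry of Mukai
lattices (see \cite{Hu} Chapter 10). These lattices have signature
$(4, 20)$. A symplectic form and a K\"ahler class together orient the
four positive directions. Guided by mirror symmetry, Szendr\H{o}i
\cite{Sz} conjectured that this orientation is preserved by every
equivalence. Huybrechts, Macr\`{\i} and Stellari proved the conjecture
in \cite{HMS2}, and Reinecke \cite{Re} extended it to twisted K3
surfaces.

Taelman \cite{Ta} showed that an equivalence between hyperk\"ahler
varieties of any dimension acts in a similar way on the
\emph{Mukai space}
\[ \Ht(X) = \mbb{R} \alpha \oplus \mrm{H}^{2}(X, \mbb{R}) \oplus
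\mbb{R} \beta , \]
which again has four oriented positive directions. So Szendr\H{o}i's
question makes sense in all dimensions. It arises as soon as one tries
to compute the action of derived equivalences on cohomology. For
deformations of the Hilbert square of a K3 surface, Taelman determined
the resulting group up to index two, and the remaining ambiguity is
exactly the orientation. The bounds of Beckmann \cite{Bec} for
$\mrm{K3}^{[n]}$ type contain the same ambiguity. As far as we know
the question has remained open in dimensions greater than two.

Our main result, Theorem \ref{thm5.1}, says that
\emph{every derived equivalence between projective hyperk\"ahler
varieties preserves the orientation}. No assumption is made on the
deformation types, and no Torelli theorem is used.

In Section 1 we recall Taelman's theorem and convert the question into
a numerical one. To the kernel $E \in \Db(Y \times X)$ of the
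equivalence we attach two polynomials, $P_{0}(E, m)$ and
$P_{1}(E, m)$. They measure the images of a point and of a curve in
$Y$. The orientation is preserved precisely when $P_{1} / P_{0}$
increases for large $m$ (Proposition \ref{prop1.1}).

In Section 2 we consider complexes on a smooth projective variety that
lift to a given twisted formal deformation. If a liftable complex is
an extension of two complexes, then either both of these lift, or else
a nonsplit extension in the opposite order lifts (Proposition
\ref{prop2.1}). This is a derived form of the method of Langton
\cite{Lt}. Its statement involves nothing but distinguished triangles,
so it can be transported by any equivalence. In Section 3 we use it to
pass from complexes to sheaves, and then to semistable sheaves.

In Section 4 we deform $Y$ in a very general direction and twist it by
a very general gerbe. The diagonal of $Y \times Y$ lifts to this
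deformation. On the other hand, every liftable complex on $Y \times Y$
acts as a scalar on the classes of points and curves (Proposition
\ref{prop4.1}). The idea of passing to a generic nonprojective formal
deformation is due to \cite{HMS2}, and generic twists were used to
remove unwanted objects in \cite{HMS1}. Kernels of equivalences in
higher dimensions were deformed by Markman \cite{Ma}. In contrast with
\cite{HMS2} and \cite{Ma}, we construct no deformation of $X$ or of
the equivalence, and we need no description of the objects on the
generic fibre.

In Section 5 these results are combined. They produce a sheaf on
$Y \times X$ with the same ratio $P_{1} / P_{0}$ as $E$, which is
semistable if $E$ has nonzero rank, and the theorem follows. For K3
surfaces this gives a short new proof of the theorem of \cite{HMS2}.
Section 6 contains the application to $\mrm{K3}^{[n]}$ type.

\section{The Mukai Space}

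All varieties are over $\mbb{C}$, and all equivalences are exact and
$\mbb{C}$-linear. Cohomology has real coefficients unless we say
otherwise. We often omit pullbacks along the projections of a product.

For a complex $A$ on a smooth projective variety write
$v(A) := \opn{ch}(A) \sqrt{\opn{td}}$. A kernel
$F \in \Db(V \times V')$ defines a functor
$\Phi_{F} : \Db(V) \ar \Db(V')$ and a linear map
\[ F^{\mrm{H}} : \mrm{H}^{*}(V) \ar \mrm{H}^{*}(V') , \qquad
a \mapsto p_{V' *}(v(F) \cdot p_{V}^{*} a) . \]
One has $v(\Phi_{F} A) = F^{\mrm{H}} v(A)$, and
$(F \circ G)^{\mrm{H}} = F^{\mrm{H}} G^{\mrm{H}}$ for the convolution
of two kernels. By Orlov's theorem every equivalence has a kernel,
unique up to isomorphism. For these facts see \cite{Hu} Chapter 5.

A \emph{hyperk\"ahler variety} is a simply connected smooth projective
variety $X$ such that $\mrm{H}^{0}(X, \Omega^{2}_{X})$ is spanned by a
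symplectic form $\sigma$. Let $2n$ be its dimension. We use the
following standard properties (see \cite{Bea}). The group
$\mrm{H}^{q}(X, \mcal{O}_{X})$ vanishes for odd $q$, and the
deformations of $X$ are unobstructed. The Beauville--Bogomolov form
$b$ on $\mrm{H}^{2}(X)$ is nondegenerate. It is positive definite on
the span of $\opn{Re} \sigma$, $\opn{Im} \sigma$ and a K\"ahler class,
and negative definite on the orthogonal complement. For classes
$\omega, \omega'$ of type $(1, 1)$, the number $b(\omega, \omega')$ is
a fixed positive multiple of
$\int_{X} \omega \omega' (\sigma \bar{\sigma})^{n - 1}$.

The form $b$ thus has one positive direction on the real $(1, 1)$
classes. Hence for two such classes
\begin{equation} \label{eqn1.1}
\ell \neq 0, \quad b(\ell, \ell) \geq 0, \quad b(\ell', \ell') > 0
\quad \Longrightarrow \quad b(\ell, \ell') \neq 0 .
\end{equation}

Extend $b$ to
$\Ht(X) := \mbb{R} \alpha \oplus \mrm{H}^{2}(X) \oplus \mbb{R} \beta$
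by making $\alpha$ and $\beta$ isotropic and orthogonal to
$\mrm{H}^{2}(X)$, with $b(\alpha, \beta) = -1$. Both are given Hodge
type $(1, 1)$. For $\lambda \in \mrm{H}^{2}(X)$ let $e_{\lambda}$ be
the skew-adjoint operator
\[ e_{\lambda} \alpha = \lambda, \qquad
e_{\lambda} \lambda' = b(\lambda, \lambda') \beta
\quad (\lambda' \in \mrm{H}^{2}(X)), \qquad
e_{\lambda} \beta = 0 . \]
It acts on $\opn{Sym}^{n} \Ht(X)$ as a derivation. Let
$\mrm{SH}(X) \subset \mrm{H}^{*}(X)$ be the subalgebra generated by
$\mrm{H}^{2}(X)$. By results of Verbitsky and of Looijenga and Lunts,
in the form given in \cite{Ta} Section 3, there is an injective linear
map
\[ \psi : \mrm{SH}(X) \ar \opn{Sym}^{n} \Ht(X), \qquad
\psi(1) = \alpha^{n}, \quad
\psi(\lambda a) = e_{\lambda} \psi(a) . \]

For the rest of this section $X$ and $Y$ are hyperk\"ahler varieties
of dimension $2n$, and $E \in \Db(Y \times X)$ is the kernel of an
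equivalence $\Db(Y) \ar \Db(X)$.

\begin{thm} \textup{(Taelman)} \label{thm1.1}
The map $E^{\mrm{H}}$ sends $\mrm{SH}(Y)$ onto $\mrm{SH}(X)$. There
are a Hodge isometry $\phi : \Ht(Y) \ar \Ht(X)$ and a real number
$u \neq 0$ such that
$\psi E^{\mrm{H}} = u \cdot \opn{Sym}^{n}(\phi) \psi$ on
$\mrm{SH}(Y)$.
\end{thm}

See \cite{Ta} Theorem B and Section 4. Over $\mbb{Q}$ one obtains a
Hodge similitude. Its multiplier is positive because
$b(\sigma, \bar{\sigma}) > 0$ on both sides, so over $\mbb{R}$ it can
be rescaled to an isometry.

Consider ordered bases $(x_{i})$ and $(y_{j})$ of two maximal positive
definite subspaces of a nondegenerate real quadratic space. The
determinant of the matrix $(b(x_{i}, y_{j}))$ is never zero. The two
bases are said to define the same \emph{orientation} if it is
positive.

\begin{dfn}
The \emph{natural orientation} of $\Ht(X)$ is the one defined by
\[ (\opn{Re} \sigma, \ \opn{Im} \sigma, \ \alpha - \beta, \ \omega) ,
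\]
where $\omega$ is a K\"ahler class.
\end{dfn}

It does not depend on $\sigma$ or $\omega$, and it is preserved by
$- \mrm{id}$. A Hodge isometry preserves the orientation of the plane
$\langle \opn{Re} \sigma, \opn{Im} \sigma \rangle$. So only the real
$(1, 1)$ part of $\Ht(X)$ matters. This part has two positive
directions, oriented by $(\alpha - \beta, \omega)$.

Fix very ample divisors $L$ on $X$ and $M$ on $Y$. For
$F \in \Db(Y \times X)$ define polynomials in $m$ by
\[ P_{j}(F, m) := \int_{X} F^{\mrm{H}}(M^{2n - j}) \, e^{m L} ,
\qquad j = 0, 1 . \]

\begin{prop} \label{prop1.1}
The polynomial $P_{0}(E, m)$ is nonzero. Let
$f(m) := P_{1}(E, m) / P_{0}(E, m)$. There is a real number $c \neq 0$
such that, as $m \ar \infty$,
\[ f(m) = \begin{cases}
f(\infty) - c / m + O(m^{-2}) & \text{if } \opn{rk} E \neq 0 , \\
c \, m + O(1) & \text{if } \opn{rk} E = 0 .
\end{cases} \]
The isometry $\phi$ preserves the natural orientation if and only if
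$c > 0$.
\end{prop}

\begin{proof}
Put $q := b(M, M) > 0$. Expanding
$\psi(e^{s M}) = (\alpha + s M + \frac{1}{2} s^{2} q \beta)^{n}$
in powers of $s$ gives
\[ \psi(M^{2n}) = N q \, \beta^{n} , \qquad
\psi(M^{2n - 1}) = N \beta^{n - 1} M , \]
where $N = n (2n - 1)! \, (q / 2)^{n - 1}$. Write
\[ x := \phi(\beta) = r \alpha + \ell + s \beta , \qquad
y := \phi(M) = r' \alpha + \ell' + s' \beta . \]
Here $\ell, \ell'$ are real $(1, 1)$ classes, $x \neq 0$,
$b(x, x) = b(x, y) = 0$ and $b(y, y) = q$. Let $x(m)$ and $y(m)$ be
the coefficients of $\beta$ in $\exp(m e_{L}) x$ and
$\exp(m e_{L}) y$. Thus
\[ x(m) = s + b(\ell, L) m + \tfrac{1}{2} r \, b(L, L) m^{2} , \qquad
y(m) = s' + b(\ell', L) m + \tfrac{1}{2} r' b(L, L) m^{2} . \]
For $a \in \mrm{SH}(X)$ the integral $\int_{X} a$ is a fixed nonzero
multiple of the coefficient of $\beta^{n}$ in $\psi(a)$. So by Theorem
\ref{thm1.1} there is a constant $N' \neq 0$ with
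\[ P_{0}(E, m) = N' q \, x(m)^{n} , \qquad
P_{1}(E, m) = N' x(m)^{n - 1} y(m) . \]
The coefficient of $m^{2n}$ in $P_{0}(E, m)$ is a positive multiple of
$\opn{rk} E$. Hence $\opn{rk} E \neq 0$ exactly when $r \neq 0$.
Let
\[ w(m) := x(m) \dot{y}(m) - \dot{x}(m) y(m) , \]
the dot denoting $\mrm{d} / \mrm{d} m$. There are three cases.

Suppose $r \neq 0$. The vector $r' x - r y$ has no $\alpha$ component,
and its square is $r^{2} q > 0$. So $r' \ell - r \ell'$ has positive
square. The polynomial $w$ has degree at most $2$, and its coefficient
of $m^{2}$ is $\frac{1}{2} b(L, L) \, b(r' \ell - r \ell', L)$. This
is nonzero by (\ref{eqn1.1}). Thus $x(m)$ and $w(m)$ both have degree
$2$.

Suppose $r = 0$ and $\ell \neq 0$. Then $\ell$ is isotropic, so $x(m)$
has degree $1$ by (\ref{eqn1.1}). If $r'$ were zero we would have
$b(\ell', \ell') = q$ and $b(\ell, \ell') = 0$, contradicting
(\ref{eqn1.1}). So $y(m)$ has degree $2$.

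Suppose $r = 0$ and $\ell = 0$. Then $x(m) = s \neq 0$, and
$b(x, y) = 0$ forces $r' = 0$. So $b(\ell', \ell') = q$, and $y(m)$
has degree $1$.

In every case $P_{0}(E, m) \neq 0$, and we have
$f = y(m) / (q \, x(m))$ and $\dot{f} = w(m) / (q \, x(m)^{2})$. This
proves the asymptotic formulas, and shows that $w(m)$ has the sign of
$c$ for large $m$.

Finally let $\phi_{m} := \exp(m e_{L}) \phi$. By continuity in $m$ it
preserves the orientation exactly when $\phi$ does. We have
$x(m) = - b(\phi_{m} \beta, \alpha)$ and
$\dot{x}(m) = b(\phi_{m} \beta, L)$, and likewise for $y$. Therefore
$w(m)$ is the limit, as $\epsilon \ar 0^{+}$, of the determinant of
the pairing between
\[ \bigl( \phi_{m}(\epsilon \alpha - \beta), \ \phi_{m} M \bigr)
\qquad \text{and} \qquad (\alpha - \epsilon \beta, \ L) . \]
For $\epsilon > 0$ the pairs $(\epsilon \alpha - \beta, M)$ and
$(\alpha - \epsilon \beta, L)$ are naturally oriented bases of
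positive planes. So $w(m) \geq 0$ for all $m$ if $\phi$ preserves the
orientation, and $w(m) \leq 0$ for all $m$ if it does not.
\end{proof}

The discriminant of a complex $F$ is
$\Delta(F) := c_{1}(F)^{2} - 2 \opn{rk}(F) \opn{ch}_{2}(F)$.

\begin{lem} \label{lem1.1}
Let $F \in \Db(Y \times X)$ have rank $\rho \neq 0$. The coefficient
of $1 / m$ in the expansion of $P_{1}(F, m) / P_{0}(F, m)$ at infinity
is
\[ - \frac{n}{\rho^{2}} \cdot
\frac{\int \Delta(F) M^{2n - 1} L^{2n - 1}}{\int M^{2n} L^{2n}} , \]
the integrals being taken over $Y \times X$.
\end{lem}

\begin{proof}
Write $c_{1}(F) = c_{Y} + c_{X}$, with $c_{Y} \in \mrm{H}^{2}(Y)$ and
$c_{X} \in \mrm{H}^{2}(X)$. The Todd classes of $X$ and $Y$ have no
term in $\mrm{H}^{2}$. Hence, omitting integral signs and terms of
order $m^{-2}$,
\[ \begin{aligned}
(2n)! \, m^{-2n} P_{0}(F, m) & =
\rho M^{2n} L^{2n} + \tfrac{2n}{m} \, c_{X} M^{2n} L^{2n - 1} , \\
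(2n)! \, m^{-2n} P_{1}(F, m) & =
c_{Y} M^{2n - 1} L^{2n} +
\tfrac{2n}{m} \opn{ch}_{2}(F) M^{2n - 1} L^{2n - 1} .
\end{aligned} \]
Now divide, and note that $c_{1}(F)^{2}$ and $2 c_{X} c_{Y}$ have the
same product with $M^{2n - 1} L^{2n - 1}$.
\end{proof}

\section{Liftable Complexes}

In this section $W$ is a smooth projective variety, and $\mcal{W}$ is
a smooth formal scheme over $\mbb{C}[[t]]$ with special fibre
$i : W \ar \mcal{W}$. We fix a finite affine open cover $\{ U_{j} \}$
of $W$, and a \v{C}ech $2$-cocycle $\theta$ with values in
$1 + t \mcal{O}_{\mcal{W}}$.

A \emph{twisted module} is a family of
$\mcal{O}_{\mcal{W}}|_{U_{j}}$-modules, with gluing isomorphisms that
satisfy the cocycle condition up to the factor $\theta$. Twisted
modules form a Grothendieck abelian category with enough flat objects.
Let $\mathsf{D}(\mcal{W}, \theta)$ be its derived category, and let
$\Db_{\mrm{c}}(\mcal{W}, \theta)$ be the subcategory of complexes with
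bounded coherent cohomology.

Since $\theta \equiv 1$ modulo $t$, a twisted module killed by $t$ is
just an $\mcal{O}_{W}$-module. This gives an exact functor $i_{*}$,
with derived left adjoint $\Li$. There is a functorial triangle
\begin{equation} \label{eqn2.1}
\mcal{P} \xrightarrow{t} \mcal{P} \ar i_{*} \Li \mcal{P} \ar
\mcal{P}[1] .
\end{equation}
All triangles below are distinguished. A triangle is \emph{split} if
its third morphism is zero.

\begin{dfn}
A complex $P \in \Db(W)$ is \emph{liftable} if $P \cong \Li \mcal{P}$
for some $\mcal{P} \in \Db_{\mrm{c}}(\mcal{W}, \theta)$.
\end{dfn}

\begin{lem} \label{lem2.1}
Let $\mcal{P} \in \Db_{\mrm{c}}(\mcal{W}, \theta)$, and let
$K \xrightarrow{a} \Li \mcal{P} \ar Q \ar K[1]$ be a triangle in
$\Db(W)$. Then there are a morphism $h : \mcal{P}' \ar \mcal{P}$ in
$\Db_{\mrm{c}}(\mcal{W}, \theta)$ and a triangle
\[ Q \ar \Li \mcal{P}' \xrightarrow{\pi} K \ar Q[1] \]
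such that $\Li(h) = a \pi$.
\end{lem}

\begin{proof}
First we check that the fibre of the counit $\Li i_{*} Q \ar Q$ is
$Q[1]$. Choose a termwise surjective flat resolution
$\mcal{F} \ar i_{*} Q$, with kernel $\mcal{N}$. The fibre is
$\mcal{N} / t \mcal{F}$, and there is an exact sequence of complexes
of $\mcal{O}_{W}$-modules
\[ 0 \ar t \mcal{F} / t \mcal{N} \ar \mcal{N} / t \mcal{N} \ar
\mcal{N} / t \mcal{F} \ar 0 . \]
The first term is isomorphic to $Q$. The second is acyclic, since
$\mcal{N}$ is acyclic and has no $t$-torsion. So the third is
isomorphic to $Q[1]$ in the derived category.

Now let $h : \mcal{P}' \ar \mcal{P}$ be the fibre of the morphism
$\mcal{P} \ar i_{*} Q$ adjoint to $\Li \mcal{P} \ar Q$. The octahedral
axiom for the composition $\Li \mcal{P} \ar \Li i_{*} Q \ar Q$ gives
the required triangle.
\end{proof}

We shall need the following facts from \cite{KS} Theorems 1.6.1 and
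1.6.4. A complex $\mcal{K}$ of $\mcal{O}_{\mcal{W}}$-modules, on an
open subset of $W$, is called \emph{cohomologically complete} if
$\mrm{R} \mcal{H}om(\mcal{O}_{\mcal{W}}[t^{-1}], \mcal{K}) = 0$.
Complexes with bounded coherent cohomology are cohomologically
complete. Conversely, if $\mcal{K}$ is bounded below and
cohomologically complete, and $\Li \mcal{K}$ has coherent cohomology,
then $\mcal{K}$ has coherent cohomology.

\begin{prop} \label{prop2.1}
Let $K \ar P \ar Q \ar K[1]$ be a triangle in $\Db(W)$, with $P$
liftable. Then at least one of the following holds\textup{:}
\begin{enumerate}
\rmitem{i} $K$ and $Q$ are both liftable.
\rmitem{ii} There is a nonsplit triangle $Q \ar P' \ar K \ar Q[1]$
with $P'$ liftable.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (ii) fails. Choose a lift $\mcal{P}_{0}$ of $P$, and let
$a_{0} : K \ar P$ be the given morphism. Suppose we have
$\mcal{P}_{m}$, and a morphism $a_{m} : K \ar \Li \mcal{P}_{m}$ with
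cone $Q$. Lemma \ref{lem2.1} gives
$h_{m} : \mcal{P}_{m + 1} \ar \mcal{P}_{m}$ and a triangle
\[ Q \ar \Li \mcal{P}_{m + 1} \xrightarrow{\pi_{m + 1}} K \ar Q[1] \]
with $\Li(h_{m}) = a_{m} \pi_{m + 1}$. By assumption this triangle
splits. Let $a_{m + 1}$ be a section of $\pi_{m + 1}$. Its cone is
$Q$, so the construction continues. For $m \geq 1$ we get
decompositions $\Li \mcal{P}_{m} \cong K \oplus Q$, in which
$\Li(h_{m})$ is $\mrm{id}_{K} \oplus 0$.

Let $\mcal{K}$ be the homotopy limit of the tower, defined by a
triangle
\[ \mcal{K} \ar \prod_{m \geq 1} \mcal{P}_{m} \xrightarrow{1 - h}
\prod_{m \geq 1} \mcal{P}_{m} \ar \mcal{K}[1] \]
in $\mathsf{D}(\mcal{W}, \theta)$. By (\ref{eqn2.1}) the functor
$i_{*} \Li$ commutes with products. So $i_{*} \Li \mcal{K}$ is the
homotopy limit of the tower with terms $i_{*} K \oplus i_{*} Q$ and
maps $\mrm{id} \oplus 0$. Since $i_{*}$ detects isomorphisms, the
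composition
\begin{equation} \label{eqn2.2}
\Li \mcal{K} \ar \Li \mcal{P}_{1} \xrightarrow{\pi_{1}} K
\end{equation}
is an isomorphism.

We claim $\mcal{K} \in \Db_{\mrm{c}}(\mcal{W}, \theta)$. If a complex
$\mcal{P}$ has coherent cohomology and $\mrm{H}^{p} \Li \mcal{P} = 0$,
then $\mrm{H}^{p} \mcal{P} = 0$, by (\ref{eqn2.1}) and Nakayama's
Lemma. Hence the $\mcal{P}_{m}$ are uniformly bounded, and $\mcal{K}$
is bounded below. Restriction to $U_{j}$ removes the twist, and it
commutes with derived products because it has an exact left adjoint.
Cohomological completeness is preserved by products and cones, so
$\mcal{K}|_{U_{j}}$ is cohomologically complete. By (\ref{eqn2.2}) and
the facts quoted above, $\mcal{K}$ has coherent cohomology. It is then
bounded, because $K$ is.

Thus $K$ is liftable. Under (\ref{eqn2.2}) the reduction of
$\mcal{K} \ar \mcal{P}_{0}$ is $a_{0}$. So the cone of
$\mcal{K} \ar \mcal{P}_{0}$ is a lift of $Q$.
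\end{proof}

\section{Reduction to Semistable Sheaves}

Let $Z$ be a connected smooth projective variety of dimension
$d \geq 2$. By a sheaf on $Z$ we mean a coherent sheaf.

\begin{dfn} \label{dfn3.1}
A \emph{Langton class} is a class $\mathsf{L}$ of objects of $\Db(Z)$,
containing $0$ and closed under isomorphisms and shifts, with the
following property. For each triangle $K \ar F \ar Q \ar K[1]$ with
$F \in \mathsf{L}$, either $K, Q \in \mathsf{L}$, or there is a
nonsplit triangle $Q \ar F' \ar K \ar Q[1]$ with $F' \in \mathsf{L}$.
\end{dfn}

Observe that $[F'] = [F]$ in the Grothendieck group $\mrm{K}_{0}(Z)$.
By Proposition \ref{prop2.1}, the essential image of the liftable
complexes under any equivalence $\Db(W) \ar \Db(Z)$ is a Langton
class. Let $\mathsf{L}$ be a Langton class.

\begin{lem} \label{lem3.1}
For $F \in \mathsf{L}$, the class $[F] \in \mrm{K}_{0}(Z)$ is an
integral linear combination of classes of sheaves belonging to
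$\mathsf{L}$.
\end{lem}

\begin{proof}
Suppose the cohomology of $F$ lies in the interval of degrees
$[p_{0}, p]$. We use induction on $p - p_{0}$, the case $p = p_{0}$
being clear. Take $K := \tau^{< p} F$ and $Q := (\mrm{H}^{p} F)[-p]$.
If $K, Q \in \mathsf{L}$ we are done by induction.

Otherwise we get $F'$ as in Definition \ref{dfn3.1}, with cohomology
in the same interval. Since
\[ \opn{Hom}(K, Q[1]) = \opn{Hom}(\mrm{H}^{p - 1} F, \mrm{H}^{p} F) ,
\]
the sheaf $\mrm{H}^{p} F'$ is the cokernel of a nonzero map to
$\mrm{H}^{p} F$. Replace $F$ by $F'$ and repeat. As $\mrm{H}^{p} F$ is
noetherian, this can happen only finitely many times.
\end{proof}

In the next two proofs we use this observation: there is no infinite
strictly increasing chain $Q_{0} \subset Q_{1} \subset \cdots$ of
torsion free sheaves in which every $Q_{j + 1} / Q_{j}$ is supported
in codimension at least $2$. Indeed, all the $Q_{j}$ would lie in the
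coherent sheaf $Q_{0}^{\vee \vee}$.

\begin{lem} \label{lem3.2}
If $\mathsf{L}$ contains a sheaf of positive rank, then it contains a
nonzero torsion free sheaf.
\end{lem}

\begin{proof}
Suppose not, and let $F_{0} \in \mathsf{L}$ be a sheaf of positive
rank. Given $F_{j}$, let $K_{j}$ be its torsion subsheaf and
$Q_{j} := F_{j} / K_{j}$. Since $Q_{j} \notin \mathsf{L}$ there is a
nonsplit exact sequence
\begin{equation} \label{eqn3.1}
0 \ar Q_{j} \ar F_{j + 1} \ar K_{j} \ar 0
\end{equation}
with $F_{j + 1} \in \mathsf{L}$. We have $K_{j + 1} \cap Q_{j} = 0$.
Hence there are inclusions
\begin{equation} \label{eqn3.2}
K_{j + 1} \subset K_{j} , \quad Q_{j} \subset Q_{j + 1} ,
\quad \text{with} \quad
Q_{j + 1} / Q_{j} \cong K_{j} / K_{j + 1} \neq 0 .
\end{equation}
The last quotient is nonzero because (\ref{eqn3.1}) does not split.
The codimension one cycles of the $K_{j}$ form a decreasing sequence
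of effective divisors, which stabilizes. From then on
$Q_{j + 1} / Q_{j}$ is supported in codimension at least $2$, a
contradiction.
\end{proof}

Given ample divisors $H_{1}, \ldots, H_{d - 1}$ on $Z$, the slope of a
sheaf of positive rank is
$\mu(F) := c_{1}(F) H_{1} \cdots H_{d - 1} / \opn{rk} F$. The
Bogomolov inequality says that a torsion free sheaf $F$ which is
semistable for this slope satisfies
\begin{equation} \label{eqn3.3}
\int_{Z} \Delta(F) H_{2} \cdots H_{d - 1} \geq 0 ;
\end{equation}
see \cite{Lg} Theorem 3.2, recalling that in characteristic zero
strong semistability just means semistability.

\begin{prop} \label{prop3.1}
Assume the class $c_{1}(F) / \opn{rk} F \in \mrm{H}^{2}(Z)$ is the
same for all $F \in \mathsf{L}$ of nonzero rank. Then every nonzero
torsion free sheaf $F \in \mathsf{L}$ satisfies
\textup{(\ref{eqn3.3})} for all nef divisors
$H_{2}, \ldots, H_{d - 1}$.
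\end{prop}

\begin{proof}
By homogeneity and continuity we may assume that
$H_{2}, \ldots, H_{d - 1}$ are ample. Choose an ample $H_{1}$. It is
enough to find a semistable torsion free sheaf with the same class in
$\mrm{K}_{0}(Z)$ as $F$. Suppose there is none. We argue as in
\cite{Lt}.

Put $F_{0} := F$. Given a torsion free $F_{j} \in \mathsf{L}$ with
$[F_{j}] = [F]$, let $K_{j}$ be its maximal destabilizing subsheaf and
$Q_{j} := F_{j} / K_{j}$. Then $Q_{j}$ is torsion free and
$\mu(K_{j}) > \mu(F)$. Our assumption gives $K_{j} \notin \mathsf{L}$.
So there is a nonsplit sequence (\ref{eqn3.1}) with
$F_{j + 1} \in \mathsf{L}$, and $F_{j + 1}$ is torsion free.

Nonzero subsheaves of $Q_{j}$ have slope less than $\mu(K_{j})$, and
those of $K_{j}$ have slope at most $\mu(K_{j})$. Therefore
$\mu(K_{j + 1}) \leq \mu(K_{j})$, and equality implies
$K_{j + 1} \cap Q_{j} = 0$. These slopes have bounded denominators and
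exceed $\mu(F)$, so they are eventually constant. From then on
(\ref{eqn3.2}) holds, so the ranks of the $K_{j}$ are eventually
constant too. For large $j$ the sheaf
$Q_{j + 1} / Q_{j} \cong K_{j} / K_{j + 1}$ thus has rank zero and
degree zero. It is then supported in codimension at least $2$, a
contradiction.
\end{proof}

\section{A Generic Deformation of the Diagonal}

We begin in the setting of Section 2. Let
$\kappa \in \mrm{H}^{1}(W, T_{W})$ be the Kodaira--Spencer class of
$\mcal{W}$. Write $\theta \equiv 1 + t \eta$ modulo $t^{2}$, so that
$\eta$ defines a class in $\mrm{H}^{2}(W, \mcal{O}_{W})$. We identify
the ring $\mrm{H}^{*}(W, \mbb{C})$ with
$\bigoplus \mrm{H}^{q}(W, \Omega^{p}_{W})$. Contraction with $\kappa$
is a derivation of this ring, sending $\mrm{H}^{p, q}$ to
$\mrm{H}^{p - 1, q + 1}$.

For a coherent sheaf $G$ on $W$ let
$\opn{at}(G) \in \opn{Ext}^{1}(G, \Omega_{W} \otimes G)$ be the Atiyah
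class, and put $a_{p}(G) := \opn{tr}(\opn{at}(G)^{p}) / p!$. This is
$\opn{ch}_{p}(G)$ multiplied by a nonzero constant depending only on
$p$. The next lemma is standard deformation theory (cf.\ \cite{BF} and
\cite{To}); we include a proof because of the twist.

\begin{lem} \label{lem4.1}
Let $\mcal{G}$ be a coherent twisted module without $t$-torsion, and
let $G := \mcal{G} / t \mcal{G}$. Then for every $p \geq 0$
\[ \kappa \ctr a_{p + 1}(G) = \pm \, \eta \cdot a_{p}(G) . \]
\end{lem}

\begin{proof}
Let $W'$ be the reduction of $\mcal{W}$ modulo $t^{2}$, and let
$\Omega' := \Omega_{W' / \mbb{C}}|_{W}$. The extension
\[ 0 \ar \mcal{O}_{W} \, \mrm{d} t \ar \Omega' \ar \Omega_{W} \ar 0 \]
has class $\pm \kappa$. Tensoring it with $G$ gives a connecting map
\[ \partial : \opn{Ext}^{1}(G, \Omega_{W} \otimes G) \ar
\opn{Ext}^{2}(G, G) , \qquad
\partial \opn{at}(G) = \pm \, \kappa \ctr \opn{at}(G) . \]

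On $U_{j}$ take the sequence of first order jets of the
$\mcal{O}_{W'}$-module $\mcal{G} / t^{2} \mcal{G}$, relative to
$\mbb{C}$. This module is flat over $\mbb{C}[t] / (t^{2})$, so the
sequence stays exact on restriction to $W$. We obtain extensions
\[ 0 \ar \Omega' \otimes G \ar J_{j} \ar G \ar 0 \]
on $U_{j}$, whose quotients by $\mrm{d} t \otimes G$ are the Atiyah
extension of $G$. The gluing maps of $\mcal{G}$ induce isomorphisms
$g_{jk} : J_{k} \ar J_{j}$ of extensions, which are the identity on
these quotients. By the Leibniz rule, multiplication by
$1 + t \eta_{jkl}$ induces the automorphism $1 + \eta_{jkl} \nu$ of
$J_{j}$, where $\nu$ is the composition
$J_{j} \ar G \cong \mrm{d} t \otimes G \subset J_{j}$. This is the
failure of the cocycle condition for the $g_{jk}$.

It follows that $\partial \opn{at}(G) = \pm \eta \cdot \mrm{id}_{G}$.
Indeed, embed $G \cong \mrm{d} t \otimes G$ in an injective module
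$I$. Extend the embedding to $\rho : \Omega' \otimes G \ar I$, and
then to maps $\rho_{j} : J_{j} \ar I|_{U_{j}}$. The differences
$\rho_{j} g_{jk} - \rho_{k}$ are maps $G \ar I$. Modulo $G$ they form
a cocycle representing $\pm \partial \opn{at}(G)$ in
$\opn{Ext}^{1}(G, I / G) \cong \opn{Ext}^{2}(G, G)$, and their
\v{C}ech coboundary is $\pm \eta \cdot \mrm{id}_{G}$.

Thus $\kappa \ctr \opn{at}(G) = \pm \eta \cdot \mrm{id}_{G}$. Compose
with $\opn{at}(G)^{p} / p!$ and take traces. Since contraction is a
derivation and the trace is cyclic, the left side becomes
$\pm \kappa \ctr a_{p + 1}(G)$; cf.\ \cite{BF} Section 4.
\end{proof}

Now let $Y$ be a hyperk\"ahler variety of dimension $2n$, and let
$W := Y \times Y$, with projections $p_{1}, p_{2}$. For a pair
$(\kappa, \eta)$ in
\[ T := \mrm{H}^{1}(Y, T_{Y}) \oplus \mrm{H}^{2}(Y, \mcal{O}_{Y}) \]
put $\kappa_{W} := p_{1}^{*} \kappa + p_{2}^{*} \kappa$ and
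$\eta_{W} := p_{1}^{*} \eta - p_{2}^{*} \eta$. For each coherent sheaf
$G$ on $W$, each $p$ and each sign, the equation
\begin{equation} \label{eqn4.1}
\kappa_{W} \ctr a_{p + 1}(G) = \pm \, \eta_{W} \cdot a_{p}(G)
\end{equation}
defines a linear subspace of $T$. Chern characters are rational
classes, so only countably many subspaces arise. We fix
$(\kappa, \eta) \in T$ outside all those which are proper.

Since deformations of $Y$ are unobstructed, there is a smooth formal
deformation $\mcal{Y}$ of $Y$ over $\mbb{C}[[t]]$ with
Kodaira--Spencer class $\kappa$. Choose a finite affine cover
$\{ V_{j} \}$ of $Y$. As $\mrm{H}^{3}(Y, \mcal{O}_{Y}) = 0$, a
\v{C}ech cocycle representing $\eta$ lifts, order by order, to a
cocycle $\tilde{\eta}$ with values in $\mcal{O}_{\mcal{Y}}$. Define
\[ \mcal{W} := \mcal{Y} \times_{\opn{Spf} \mbb{C}[[t]]} \mcal{Y} ,
\qquad
\theta := \exp \bigl( t (p_{1}^{*} \tilde{\eta} -
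p_{2}^{*} \tilde{\eta}) \bigr) , \]
using the cover $\{ V_{j} \times V_{k} \}$. The first order classes of
$(\mcal{W}, \theta)$ are $\kappa_{W}$ and $\eta_{W}$. From now on
``liftable'' refers to this deformation.

\begin{prop} \label{prop4.1}
\begin{enumerate}
\item The structure sheaf $\mcal{O}_{\mrm{diag}}$ of the diagonal in
$Y \times Y$ is liftable.
\item Let $G \in \Db(Y \times Y)$ be liftable. Then there is a number
$e(G)$ such that $G^{\mrm{H}}(a) = e(G) \, a$ for all
$a \in \mrm{H}^{4n - 2}(Y) \oplus \mrm{H}^{4n}(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
1.\ The induced cover of the diagonal $\mcal{Y} \subset \mcal{W}$ is
$\{ V_{j} \cap V_{k} \}$. On it, $p_{1}^{*} \tilde{\eta}$ and
$p_{2}^{*} \tilde{\eta}$ are the images of $\tilde{\eta}$ under two
refinement maps. So their difference is the coboundary of a
$1$-cochain $\xi$. Gluing copies of $\mcal{O}_{\mcal{Y}}$ by
$\exp(t \xi)$ gives a coherent twisted module without $t$-torsion,
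whose reduction is $\mcal{O}_{\mrm{diag}}$.

\medskip \noindent
2.\ A coherent $t$-torsion module is an iterated extension of modules
$i_{*} Q$, and $[\Li i_{*} Q] = 0$ in $\mrm{K}_{0}(W)$. Decomposing a
lift of $G$ into its cohomology modules and discarding their
$t$-torsion, we may therefore assume $G = \mcal{G} / t \mcal{G}$ as in
Lemma \ref{lem4.1}.

Then (\ref{eqn4.1}) holds at our chosen point of $T$, and hence on all
of $T$. Writing $\gamma := \opn{ch}(G)$, this says that
\[ (p_{1}^{*} \bar{\sigma} - p_{2}^{*} \bar{\sigma}) \gamma = 0 ,
\qquad
\kappa'_{W} \ctr \gamma = 0 \quad
\text{for all } \kappa' \in \mrm{H}^{1}(Y, T_{Y}) . \]
Since $\gamma$ is real we also have
$(p_{1}^{*} \sigma - p_{2}^{*} \sigma) \gamma = 0$. Contract this
equation with $\kappa'_{W}$. As $\kappa' \ctr \sigma$ runs through all
of $\mrm{H}^{1, 1}(Y)$, we conclude that
$(p_{1}^{*} \lambda - p_{2}^{*} \lambda) \gamma = 0$ for every
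$\lambda \in \mrm{H}^{2}(Y)$. So the map
$g(a) := p_{2 *}(\gamma \cdot p_{1}^{*} a)$ satisfies
\[ g(a) = a \cdot g(1) \qquad \text{for } a \in \mrm{SH}(Y) . \]

Write $g(1) = e + \zeta + \cdots$, with $e \in \mbb{Q}$,
$\zeta \in \mrm{H}^{1, 1}(Y)$, and the remaining terms of degree at
least $4$. We claim that $\zeta = 0$. Contraction with
$p_{1}^{*} \kappa'$ lowers the holomorphic degree in the first factor,
so its image is killed by $p_{2 *}$. Applying $p_{2 *}$ to
$\kappa'_{W} \ctr \gamma = 0$ therefore gives
$\kappa' \ctr \zeta = 0$. Now
$\sigma^{n} \bar{\sigma}^{n - 1} \zeta = 0$ by type, and contracting
this with $\kappa'$ yields
\[ n \, (\kappa' \ctr \sigma) \, \zeta \,
(\sigma \bar{\sigma})^{n - 1} = 0 . \]
So $\zeta$ is orthogonal to all of $\mrm{H}^{1, 1}(Y)$ for the form
$b$, and the claim follows.

By the hard Lefschetz theorem
$\mrm{H}^{4n - 2}(Y) \oplus \mrm{H}^{4n}(Y) \subset \mrm{SH}(Y)$. On
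this subspace $g$ is thus multiplication by $e$, while multiplication
by $\sqrt{\opn{td}_{Y}}$ is the identity, because $c_{1}(Y) = 0$.
Since
$G^{\mrm{H}}(a) = \sqrt{\opn{td}_{Y}} \cdot
g(\sqrt{\opn{td}_{Y}} \cdot a)$,
we can take $e(G) := e$.
\end{proof}

\begin{rem}
The twist is essential. With $\theta = 1$ the sheaf
$\mcal{O}_{Y \times Y}$ would be liftable, and part 2 of the
proposition would be false.
\end{rem}

\section{Preservation of the Orientation}

We can now prove the main result.

\begin{thm} \label{thm5.1}
Let $X$ and $Y$ be projective hyperk\"ahler varieties, and let
$\Phi : \Db(Y) \ar \Db(X)$ be an equivalence. Then the Hodge isometry
$\phi : \Ht(Y) \ar \Ht(X)$ of Theorem \textup{\ref{thm1.1}} preserves
the natural orientation.
\end{thm}

\begin{proof}
Derived equivalent varieties have the same dimension, say $2n$. Let
$E$ be the kernel of $\Phi$. We must show that the nonzero number $c$
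of Proposition \ref{prop1.1} is positive.

The functor
\[ \Db(Y \times Y) \ar \Db(Y \times X) , \qquad G \mapsto E \circ G ,
\]
is an equivalence; a quasi-inverse is convolution with the kernel of
$\Phi^{-1}$. Let $\mathsf{L}$ be the essential image of the liftable
complexes. It is a Langton class on $Z := Y \times X$, and
$E \in \mathsf{L}$ by Proposition \ref{prop4.1}(1).

By Proposition \ref{prop4.1}(2), for each $F \in \mathsf{L}$ there is
a number $e$ such that $F^{\mrm{H}} = e \, E^{\mrm{H}}$ on
$\mrm{H}^{4n - 2}(Y) \oplus \mrm{H}^{4n}(Y)$. By Poincar\'e duality,
$v(F)$ and $e \, v(E)$ have the same K\"unneth components in
$\mrm{H}^{\leq 2}(Y) \otimes \mrm{H}^{*}(X)$. In particular
\begin{equation} \label{eqn5.1}
\opn{rk} F = e \opn{rk} E , \qquad c_{1}(F) = e \, c_{1}(E) , \qquad
P_{j}(F, m) = e \, P_{j}(E, m) .
\end{equation}
The polynomial $P_{0}(-, m)$ is additive on $\mrm{K}_{0}(Z)$, and
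$P_{0}(E, m) \neq 0$. So Lemma \ref{lem3.1} provides a sheaf
$F \in \mathsf{L}$ with $e \neq 0$.

\medskip \noindent
\emph{Case 1: $\opn{rk} E \neq 0$.} Then $F$ has positive rank, and by
Lemma \ref{lem3.2} we may replace it by a nonzero torsion free sheaf
in $\mathsf{L}$. For the new $F$ we still have $e \neq 0$. By
(\ref{eqn5.1}) the assumption of Proposition \ref{prop3.1} is
satisfied. The pullbacks of $M$ and $L$ to $Z$ are nef, so
\[ \int_{Z} \Delta(F) M^{2n - 1} L^{2n - 1} \geq 0 . \]
The ratio $P_{1} / P_{0}$ is the same for $F$ as for $E$. Hence Lemma
\ref{lem1.1} gives $c \geq 0$, and so $c > 0$.

\medskip \noindent
\emph{Case 2: $\opn{rk} E = 0$.} By Proposition \ref{prop1.1} and
(\ref{eqn5.1}), the polynomial $P_{0}(F, m)$ is nonzero, the degree of
$P_{1}(F, m)$ is larger by one, and $c$ is the ratio of their leading
coefficients. We show that both leading coefficients are positive.

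Choose general divisors $M_{1}, \ldots, M_{2n} \in |M|$. Their
pullbacks to $Z$ form a regular sequence on $F$, since at each step
there are only finitely many associated points to avoid. Let
$C := M_{1} \cap \cdots \cap M_{2n - 1}$ and $S := C \cap M_{2n}$.
Then the derived restrictions of $F$ to $C \times X$ and $S \times X$
are sheaves. Hence
\[ A_{0} := \Phi_{F}(\mcal{O}_{S}) \qquad \text{and} \qquad
A_{1} := \Phi_{F}(\mcal{O}_{C}(k M)) \]
are sheaves on $X$, the first because $S$ is finite, and the second
for $k \gg 0$ by Serre vanishing. We have $v(\mcal{O}_{S}) = M^{2n}$,
and $v(\mcal{O}_{C}(k M)) = M^{2n - 1} + k' M^{2n}$ for some number
$k'$. So
\[ \int_{X} v(A_{0}) e^{m L} = P_{0}(F, m) , \qquad
\int_{X} v(A_{1}) e^{m L} = P_{1}(F, m) + k' P_{0}(F, m) . \]
For a nonzero sheaf $A$ the lowest degree term of $v(A)$ is the class
of a nonzero effective cycle. Therefore $\int_{X} v(A) e^{m L}$ has
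positive leading coefficient. Applying this to $A_{0}$ and $A_{1}$ we
get $c > 0$.
\end{proof}

The kernel of an equivalence need not be a sheaf, let alone a
semistable one. Nevertheless it satisfies an inequality of Bogomolov
type:

\begin{cor}
Let $E$ be the kernel of an equivalence between hyperk\"ahler
varieties $Y$ and $X$ of dimension $2n$. If $\opn{rk} E \neq 0$ then
\[ \int_{Y \times X} \Delta(E) M^{2n - 1} L^{2n - 1} > 0 \]
for all ample divisors $M$ on $Y$ and $L$ on $X$.
\end{cor}

\begin{proof}
We may assume $M$ and $L$ are very ample. Now combine the inequality
$c > 0$ with Lemma \ref{lem1.1}.
\end{proof}

\begin{cor}
Let $X$ be a hyperk\"ahler variety. No autoequivalence of $\Db(X)$
acts on $\mrm{H}^{2p}(X)$ as multiplication by $(-1)^{p}$ for all $p$.
\end{cor}

\begin{proof}
For such an autoequivalence we could take
$\phi(\alpha) = \alpha$, $\phi(\beta) = \beta$ and
$\phi|_{\mrm{H}^{2}(X)} = - \mrm{id}$. This isometry reverses three of
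the four positive directions.
\end{proof}

\section{Varieties of $\mrm{K3}^{[n]}$ Type}

In this section $X$ is deformation equivalent to the Hilbert scheme of
$n \geq 2$ points on a K3 surface. The \emph{derived monodromy group}
of $X$, introduced in \cite{Ta}, consists of the automorphisms of
$\mrm{H}^{*}(X, \mbb{Q})$ that are compositions of two kinds of maps:
parallel transport operators, and maps $E^{\mrm{H}}$ induced by
equivalences between projective deformations of $X$. It acts on
$\Ht(X)$, an equivalence acting by one of the isometries $\pm \phi$ of
Theorem \ref{thm1.1}. Let $\Gamma(X) \subset \mrm{O}(\Ht(X))$ be its
image.

Taelman \cite{Ta} for $n = 2$, and Beckmann \cite{Bec} for all $n$,
found a lattice
\[ \Lambda \cong U^{4} \oplus E_{8}(-1)^{2} \oplus
\langle 2 - 2n \rangle \]
in $\Ht(X)$ such that
\begin{equation} \label{eqn6.1}
\widehat{\mrm{O}}^{+}(\Lambda) \subset \Gamma(X) \subset
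\mrm{O}(\Lambda) .
\end{equation}
Here $\mrm{O}^{+}(\Lambda)$ denotes the group of orientation
preserving isometries, and $\widehat{\mrm{O}}^{+}(\Lambda)$ is its
subgroup acting as $\pm 1$ on the discriminant group.

\begin{cor}
One has $\Gamma(X) \subset \mrm{O}^{+}(\Lambda)$. If $n = 2$, or if
$n - 1$ is a prime power, then $\Gamma(X) = \mrm{O}^{+}(\Lambda)$.
\end{cor}

\begin{proof}
Parallel transport preserves the natural orientation, because a
symplectic form and a K\"ahler class can be chosen to vary
continuously in a family. The sign $\pm 1$ has no effect on the
orientation. So the inclusion follows from Theorem \ref{thm5.1}.

The automorphisms of the discriminant form of $\Lambda$ are the
classes $u \in \mbb{Z} / (2n - 2)$ with $u^{2} \equiv 1$ modulo
$4(n - 1)$. For the stated values of $n$ the only such classes are
$\pm 1$. Then
$\widehat{\mrm{O}}^{+}(\Lambda) = \mrm{O}^{+}(\Lambda)$, and
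(\ref{eqn6.1}) gives the equality.
\end{proof}

\begin{rem}
For the other values of $n$, the corollary reduces the computation of
$\Gamma(X)$ to that of its action on the discriminant group. We have
not addressed this question, nor have we treated equivalences between
categories of twisted sheaves.
\end{rem}

\end{document}
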